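# Yudovich's uniqueness theorem fails in a Lipschitz domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded, simply connected Lipschitz domain, smooth except at one boundary point, and a Hölder continuous initial vorticity for which the unforced two-dimensional Euler equations have a continuum of global solutions with bounded vorticity. The solutions are classical away from that point, transport their vorticity, and conserve energy. In particular, weak solutions of the lake equations on non-smooth lakes need not be unique.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be bounded and simply connected. A *Yudovich solution* of the Euler equations is a distributional solution $\omega\in L^\infty((0,\infty)\times\Omega)$ of
$$
\partial_t\omega+\operatorname{div}(u\omega)=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\omega,\quad \psi\in H^1_0(\Omega),\qquad \omega|_{t=0}=\omega_0. \tag{1}
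$$
This is the case $b\equiv1$ of the lake equations with depth $b$.

Global solutions exist without any regularity of $\partial\Omega$, by Gérard-Varet and Lacave [GL]. Existence was extended to rough lakes in [LNP], and to punctured lakes by Hientzsch, Lacave and Miot [HLM]. The latter point out that uniqueness, known for smooth lakes [BM, LNP], is open for non-smooth ones. Already for (1), Agrawal and Nahmod [AN2] describe it as a major open problem.

**Previous results.** Uniqueness for all bounded data holds in the following domains:

- smooth domains, by Yudovich [Y];
- domains with finitely many corners of angle at most $\pi/2$ [BDT, LMW, DT];
- a class of domains containing the $C^{1,\alpha}$ domains with $\alpha>1/2$ and the convex $C^{1,\alpha}$ domains [AN2].

In rougher domains, uniqueness is known under conditions on the sign or support of $\omega_0$, or when $\omega_0$ is constant near the boundary, together with geometric assumptions [La, LZ, HZ, AN1].

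On the negative side, particles can reach a rough boundary and vorticity can lose continuity there [KZ, LZ, HZ]. These examples do not give two solutions. Nonuniqueness is known in the plane for *unbounded* vorticity, with a force [V] and recently without one [Ch, Co, HQSZ]. To our knowledge, no counterexample with bounded vorticity was known in any domain.

**Theorem 1.** *There exist a bounded simply connected Lipschitz domain $\Omega$, whose boundary is $C^\infty$ except at the point $0$, an exponent $\alpha>0$, and*
$$\omega_0\in C^\alpha(\overline\Omega)\cap C^\infty(\overline\Omega\setminus\{0\}),$$
*such that (1) has a continuum of global Yudovich solutions. Two of them differ at a sequence of times $t_n\downarrow0$. Each of these solutions has the following properties.*

1. *The functions $u$ and $\omega$ are continuous on $[0,\infty)\times\overline\Omega$ and belong to $C^1([0,\infty);C^\infty(\overline\Omega\setminus\{0\}))$.*
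2. *The flow of $u$ consists of area-preserving diffeomorphisms of $\Omega$ and transports $\omega$.*
3. *The kinetic energy is conserved.*

Thus no particle reaches the boundary, and no vorticity is created there. The construction is local, which gives the following consequence.

**Corollary 2.** *Let $\Omega$ be this domain. Let $(\Omega,b)$ be a lake without island, or a lake punctured at an interior point with any prescribed circulation, in the sense of [HLM]. Suppose $b=1$ near the singular boundary point. Then some bounded initial potential vorticity has two distinct weak solutions of the vorticity formulation on an interval $[0,T]$.*

We do not settle uniqueness in polygons, convex domains or $C^1$ domains, or for punctured lakes with a smooth shore.

**The mechanism.** As one zooms in on $0$, the opening of $\Omega$ alternates between $\pi/4$ and almost $2\pi$. The narrow parts shield small scales from large ones.

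In the $n$-th narrow part we put a *driver*: a vortex that pulls two thin tapes of vorticity past a tiny bump in the shore. This emits a weak, rapidly oscillating signal of prescribed shape. The next wide part magnifies the signal into a Smale horseshoe.

In the horseshoe we put a weak, finely striated *tracer* of vorticity. A tiny displacement of tracer $n$ produces a much larger change in its far field, which then displaces tracer $n-1$. The times required are summable, so a perturbation can arrive from $n=\infty$.

Seeding the finest scale and passing to the limit is also the scheme of [Ch, HQSZ], where unbounded vorticity supplies the fast time scales. Here they come from the boundary. Section 2 uses the Lie bracket method of control theory (see [AC, BT]) and Runge's theorem, which Glass and Horsin [GH] used to steer fluid particles. The stability estimates follow the Lagrangian method of [MP].

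## 2. A horseshoe generated by two corner flows

Let $S=\{z=x+iy:0<y<\pi\}$, and let $z^*=\bar z+i\pi$ be the reflection in its midline. For $\theta\in(1,2]$ and $k\ge1$ put
$$
H_k=e^{-kx}\sin ky,\qquad V_k=e^{2\theta x}\nabla^\perp H_k,\qquad V_0=-\tfrac1\pi e^{2\theta x}\nabla^\perp(e^x\sin y).
$$
These fields are potential flows in a sector of opening $\theta\pi$, written in logarithmic coordinates.

Fix $0\le\chi_0\in C_c^\infty(1,2)$, not identically zero, and define
$$
h(\zeta)=\int_0^\infty e^{i\xi\zeta-\xi-1/\xi}\,d\xi,\qquad \kappa(x)=\int y\,\chi_0(y)\operatorname{Re}h(x+iy)\,dy .
$$
The function $h$ is holomorphic near $\{\operatorname{Im}\zeta\ge0\}$. On that set, $h$ and all its derivatives decay faster than any power of $|\zeta|$. The function $\kappa$ is Schwartz, and $\hat\kappa$ vanishes only at $0$.

In coordinates $p=(p_1,p_2)$, with the maximum norm, our model horseshoe is
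$$
P(p)=\big(8(p_1\mp\tfrac12),\ \tfrac18p_2\pm\tfrac12\big)\quad\text{on}\quad R_\pm=\{|p_1\mp\tfrac12|\le\tfrac25,\ |p_2|\le2\}.
$$
Write $R=R_+\cup R_-$ and $B=\{|p|\le4\}$. We regard these as subsets of $S$ through the chart $z=i\pi/4+\rho e^{-i\pi/4}(p_1+ip_2)$.

**Lemma 3.** *For every $\varepsilon>0$ there are $\theta\in(1.96,2)$, $\rho>0$, a compact rectangle $\mathcal K\subset S$, and $w_1,w_2\in C_c^\infty(\mathbb R)$ orthogonal to all cubic polynomials, such that the following hold.*

*(a) $B\subset\operatorname{int}\mathcal K$. On $B$, the vectors $V_0$ and $-\nabla H_1$, written in the chart, lie in the cone $\{4|q_2|<q_1\}$.*

*(b) Put $r_k=\kappa*w_k$. The trajectories of $r_1(s)V_1+r_2(s)V_2$ starting in $R$ at $s=-\infty$ stay in a compact subset of $\operatorname{int}\mathcal K$. The map from $s=-\infty$ to $s=+\infty$ is within $\varepsilon$ of $P$ in $C^1(R)$.*

*Proof.* At $z=i\pi/4$, both vectors in (a) point in the direction $e^{-i\pi/4}$. So the cone condition holds for small $\rho$.

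First take $\theta=2$. The coordinate $w=e^{-2x+2iy}$ maps $\{0<y<\pi/2\}$ onto the upper half-plane $\mathbb H$. It turns $e^{-4x}dx\,dy$ into a multiple of Lebesgue measure, and
$$H_1=\operatorname{Im}w^{1/2},\qquad H_2=\operatorname{Im}w.$$

Let $\mathcal A$ consist of the Hamiltonians in $C^\infty(\mathbb H)$ whose flow maps, on every compact set where they are defined, are $C^1$ limits of endpoint maps of $r_1V_1+r_2V_2$. Here the controls $r_k$ range over compactly supported step functions of mean zero.

The Trotter and commutator product formulas converge in $C^1$ on compact sets. Hence $\mathcal A$ is a closed Lie algebra under the Poisson bracket. In a commutator each flow is run for opposite times. Therefore $\mathcal A$ also contains $\{H_2,H_1\}$ and is invariant under $\{H_2,\cdot\}$, which is a multiple of $\partial_{\operatorname{Re}w}$. It follows that $\mathcal A$ contains $\operatorname{Im}w^{1/2-k}$ for every $k\ge1$.

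By Schwarz reflection and Runge's theorem, real polynomials in $1/w$ are dense in the holomorphic functions on $\mathbb H$. So $\mathcal A$ contains all harmonic functions. Since $\{w^j,\bar w^k\}$ is a nonzero multiple of $w^{j-1}\bar w^{k-1}$, it contains all real polynomials in $\operatorname{Re}w,\operatorname{Im}w$. Thus $\mathcal A=C^\infty(\mathbb H)$.

The map $P$ is the restriction of a composition of compactly supported Hamiltonian flows. Indeed, apply $\operatorname{diag}(8,1/8)$, then translate the two rectangles vertically, then horizontally; they remain disjoint throughout. Transplant this map to a $\rho$-neighbourhood of $i\pi/4$ using the area coordinates $((1-e^{-4x})/4,\,y)$. In the chart, the result tends to $P$ in $C^1$ as $\rho\to0$. This gives (b), with $\varepsilon/2$, for $\theta=2$ and mean-zero step controls.

The endpoint map depends continuously, in $C^1$, on $\theta$ and on the controls in $L^1(\mathbb R)$. Finally, the functions $\kappa*\phi^{(4)}$, $\phi\in C_c^\infty$, are dense among mean-zero $L^1$ functions. To see this, note that a bounded function annihilating them has Fourier transform supported at $0$, and so is constant. ∎

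## 3. The domain

**Parameters.** Fix a large absolute constant $E$ and apply Lemma 3 with $\varepsilon=1/E$. Next fix a large constant $W$. Last, take $L_1$ large. For $n\ge1$ define
$$
L_n=(\tfrac{11}{10})^{n-1}L_1,\quad \tau_n=e^{-L_n},\quad \mu_n=\tau_n^{1/2},\quad x_n=2000L_n,\quad x_n'=x_n+7L_n,
$$
$$
D_n=\tau_n^{-1/1000},\qquad N_n=\Big\lfloor\frac{(E-2)L_n}{\log 8}\Big\rfloor,\qquad t_n=\mu_n(D_n^2+N_nD_n),\qquad t_0=t_1 .
$$
Then
$$
t_{n+1}\le\mu_n,\qquad t_{n-1}\le\mu_n\tau_n^{-1/20},\qquad \tau_n^{1/2}\le(1\pm\tfrac{3\varepsilon}8)^{N_n}\le\tau_n^{-1/2}. \tag{2}
$$

Constants $c,C$ are independent of $L_1$, of $n$, and of the truncation index $M$ used below. The symbol $o(1)$ refers to $L_1\to\infty$, uniformly in $n$ and $M$. In an *exponent*, $O(1)$ denotes a quantity bounded by an absolute constant, independent of $E$.

Let $\vartheta=1$ on $(-\infty,0)$, let $\vartheta=\theta$ on each interval $[x_n+L_n,x_n+8L_n]$, and let $\vartheta=1/4$ elsewhere. Define an entire function $g_0$ by
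$$
g_0(i\pi/2)=0,\qquad g_0'(z)=\frac1{W\sqrt\pi}\int_{\mathbb R}\vartheta(\xi)\,e^{-(z-i\pi/2-\xi)^2/W^2}d\xi .
$$
Add the bumps by setting
$$
k_n(z)=\tau_n^2\,h\Big(\frac{z-x_n}{\tau_n}\Big)e^{-(z-x_n)^2},\qquad g=g_0+\sum_n\big(k_n(z)+\overline{k_n(z^*)}\big).
$$
Finally put
$$
f=\frac{e^{-g}}{1+e^{-g}},\qquad \Omega=f(S),\qquad J=|f'|^2,
$$
and write $J_n=J(x_n+i\pi/2)$ and $J_n'=J(x_n'+i\pi/2)$.

**Lemma 4.**

*(a) The map $f$ is conformal onto a bounded Lipschitz domain. Its boundary is smooth except at $0=f(+\infty)$.*

*(b) We have $J(z^*)=J(z)$, $J\le C$ and $|\nabla\log J|\le C$. For $x\ge0$, $J\asymp\exp(-2\int_0^x\vartheta)$.*

*(c) If $|x-x_n|\le L_n$, then $J(z')\le CJ(z)e^{\frac34|x-x'|}$ for all $z'\in S$.*

*(d) Put $\tau=\tau_n$ and $\hat J=J(x_n+\cdot)/J_n$. For $|x|\le2$ and $0\le y\le\pi/2$,*
$$
\hat J^{-1}=e^{x/2}\big(1-8\tau\operatorname{Re}h'(z/\tau)+O(\tau^2)\big).
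$$
*In $C^1$ on fixed compact subsets of $S$,*
$$
\hat J=e^{-x/2}+O(\tau^{44}),\qquad J(x_n'+\cdot)/J_n'=e^{-2\theta x}+O(\tau^{44}).
$$

*Proof.* On $\overline S$, the derivative $g'$ is within $O(1/W)+o(1)$ of the real interval $[1/4,\theta]$, and $g''$ is bounded. Also $g(z^*)=\overline{g(z)}$.

In particular $\operatorname{Re}g'>0$, so $g$ is injective, and $|\operatorname{Im}g|\le\pi-c$. Hence $e^{-g}$ is injective and omits a sector around the negative real axis. On $y=0$, the arguments of $e^{-g}$ and of the tangent vector $g'e^{-g}$ lie in a compact subinterval of $(0,\pi)$. Therefore
$$e^{-g}(S)=\{w:\operatorname{Re}w>\Phi(|\operatorname{Im}w|)\}$$
for a Lipschitz function $\Phi$. As $x\to-\infty$, we have $g=z+\mathrm{const}+O(e^{-cx^2})$, with all derivatives. So $\partial\Omega$ is smooth at $f(-\infty)=1$. This proves (a).

For (b), use $J=|g'|^2e^{-2\operatorname{Re}g}|1+e^{-g}|^{-4}$ and $\operatorname{Re}g=\int_0^x\vartheta+O(W)$.

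For (c), the interval of length $7L_l$ on which $\vartheta=\theta$ is followed by a length $190L_l$ on which $\vartheta=1/4$, before $x_{l+1}-L_{l+1}$ is reached. Thus $2\int_{x'}^x\vartheta\le\frac34(x-x')$ for $0\le x'\le x$. All other cases follow from (b).

For (d), $g_0'$ equals $1/4$ near $x_n$ and $\theta$ near $x_n'$, up to $O(e^{-cL_n^2})$. At both places $e^{-g}=O(\tau^{499})$. Near $x_n$ we have $k_n=O(\tau^2)$ and $k_n'(x_n+z)=\tau h'(z/\tau)+O(\tau^2)$. The other bumps, and $k_n$ itself away from $y=0$, are smaller than any power of $\tau$. ∎

## 4. The Euler equations in the strip

In the coordinate $z$, the flow $Z_t$ preserves $J\,dz$ and solves
$$
\dot Z=v(t,Z),\qquad v=J^{-1}\nabla^\perp Gm_t,\qquad m_t=(Z_t)_\#(J\omega_0\,dz). \tag{3}
$$
Here $G$ is the Dirichlet Green operator of $S$, with kernel
$$
G(z,z')=-\frac1\pi\sum_{k\ge1}\frac1k e^{-k|x-x'|}\sin ky\,\sin ky' . \tag{4}
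$$
Its derivatives of order $l\ge1$ satisfy
$$
|\nabla^lG|\le C_le^{-|x-x'|}(1+|z-z'|^{-l}). \tag{5}
$$

Put $\lambda(r)=r\log(e+1/r)$. We use two standard estimates.

First, suppose $Y$ and $\tilde Y$ push $|m|$ forward to measures with densities at most $A$, supported in a set of bounded diameter. Then
$$
\|\nabla G(Y_\#m-\tilde Y_\#m)\|_\infty\le CA\,\lambda\big(\sup|Y-\tilde Y|\big). \tag{6}
$$
This follows from (5) by splitting the integral where $|z-Y|=2\sup|Y-\tilde Y|$. The same splitting gives the usual log-Lipschitz estimate, with modulus $\lambda$.

Second, suppose $d(0)=0$ and $\dot d\le\Lambda(t)d+C\lambda(d)+F(t)$ on $[0,T]$, where $T\le1$, $\Lambda,F\ge0$ and $\int\Lambda\le C$. Since $\lambda(r)\le C(r+e^{-1/T})/T$, Gronwall's lemma gives
$$
d(t)\le C\int_0^tF+Ce^{-1/T}. \tag{7}
$$

Call $\{|x-x_n|\le L_n\}$ the $n$-th *slow zone*. The next lemma is immediate from (5) and Lemma 4(b),(c).

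**Lemma 5.** *If $|\omega|\le1$, then $v$ is bounded and log-Lipschitz in every slow zone, with constants independent of $n$. Crossing the $n$-th slow zone takes time at least $cL_n$.*

Bounded data that vanish near the tip therefore have a canonical global solution. Given $T$, choose a slow zone beyond the support that cannot be crossed in time $T$. Beyond it, modify $J$ smoothly so that it equals $e^{-2x}$ for large $x$. Then (3) is the Euler system for a smooth metric on the closed disc.

Yudovich's theory applies to this system with its usual proof [Y, MP]. It gives existence, uniqueness, conservation of energy, and continuous dependence of the flow on the datum in $L^\infty$. By Lemma 5 the vorticity never reaches the modified region, so the solution solves (1).

## 5. The drivers

We drop the index $n$ when only one stage is involved. Put
$$
s_j=D^2+jD,\qquad U_k(s)=\sum_{j=0}^{N-1}r_k(s-s_j-D/2),
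$$
so that $t_n=\mu s_N$. The functions $U_k$ are uniformly bounded.

By Lemma 4(b), $\Gamma:=J_n/J_n'\asymp\tau^{-1/2-12\theta}$. Define
$$
b_k=\frac{\pi}{8k^2}\,\Gamma^{-1}\tau^{-6-7k}\quad(k=1,2).
$$
Then $\tau^5\le b_2\le\tau^4$ and $b_1=4\tau^7b_2$.

*Driver $n$* is the vorticity whose measure $J\omega\,dz$ is $\mu J_n(m^0+m^1+m^2)$, translated by $x_n$. Its three parts are as follows.

- The *base* $m^0$ has a fixed density in $C_c^\infty((-1,1)\times(0,\pi))$. This density is even in $x$, odd across $y=\pi/4,\pi/2,3\pi/4$, and nonnegative for $y<\pi/4$. By Hopf's lemma we may normalize it so that $\nabla^\perp Gm^0(0)=(1,0)$.
- The *tape* $m^1$ is the measure
$$
b_k\sum_{j=0}^{N-1}w_k(-x/\tau-s_j-D/2)\,\chi_0(y/\tau)\,dz \tag{8}
$$
with $k=1$.
- The *tape* $m^2$ is (8) with $k=2$, minus its reflection under $z\mapsto z^*$.

A *tracer at stage $n$* is any continuous vorticity supported in $x_n'+R$ and bounded by $\tau_n^{E/5}$. A datum is *admissible* if it is the sum of drivers $1,\dots,M-1$ and tracers at stages $1,\dots,M$. We call these pieces, transported by the flow, *clusters*.

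By Lemma 5, for $t\le t_1$,
$$
\text{driver $n$ stays in }\{|x-x_n|\le2\},\qquad \text{tracer $n$ stays in }\{x_n+4\le x\le x_{n+1}-4\}. \tag{9}
$$

**Proposition 6.** *Take an admissible datum and $n\le M$. Let $v^\flat$ be the velocity generated by all clusters except tracer $n$. For $0\le\mu s\le t_{n-1}$,*
$$
\mu\,v^\flat(\mu s,x_n'+\cdot)=U_1(s)V_1+U_2(s)V_2+O(\tau^{4/5})\quad\text{in }C^1(\mathcal K). \tag{10}
$$
*When $n=M$, the functions $U_k$ are replaced by zero.*

*Proof.* **Step 0: the other clusters.** Tracers $n-1$ and $n$ have vorticity at most $\tau^{45}$. Apart from these and driver $n$, every cluster is at horizontal distance at least $180L_n$ from $x_n$.

By (5) and Lemma 4(c), the clusters other than driver $n$ contribute $O(\tau^{45}J_n)$ to $\nabla\psi$ on $|x-x_n|\le2$. Excluding tracer $n$, they contribute $O(\tau^{38}J_n)$ to $\psi$ in $C^2(x_n'+\mathcal K)$. Their contribution to (10) is thus $O(\tau^{13})$.

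It remains to compute the field of driver $n$. For the rest of this proof, translate by $x_n$ and write $t$ for $\mu$ times the physical time. Then $s=t/\tau$, and by (2) we have $t\le T:=\tau^{19/20}$. The particles of the driver obey
$$
\dot Z=\hat J^{-1}\nabla^\perp G(m^0_t+m^1_t+m^2_t)+O(\tau^{44}). \tag{11}
$$

**Step 1: a reference flow.** Let $\bar Z,\bar v,\bar m_t$ solve (3) with weight $e^{-x/2}$ and initial measure $m^0$. This is a fixed smooth solution on a short time interval. It is obtained by solving in $0<y<\pi/4$ and reflecting. Hence, with $K_k=e^{kx}\sin ky$,
$$
\int K_k\,d\bar m_t=0\qquad(k=1,2,3). \tag{12}
$$
Also $\bar v(0,0)=(1,0)$, and $\partial_y\bar v_2(0,0)=0$ by evenness in $x$.

The tapes generate velocity $O(b_2)$. By (6) and (7), $|Z-\bar Z|\le CTb_2$ on the base. Using (6) again and Lemma 4(d), the velocity near $z=0$ is
$$
\big(1-8\tau\operatorname{Re}h'(z/\tau)+O(\tau^2)\big)\bar v+O(\tau^4). \tag{13}
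$$

**Step 2: the signal of a tape.** Let $m$ be the measure (8). Its total variation is $|m|\le CN\tau^2b_k$. On its support, $|z|\le T$ and $y\asymp\tau$.

For such $z$, (13) gives
$$
Z_t(z)=z+t+O(T^2),\qquad |Z_t-\bar Z_t|\le C\tau T.
$$
In particular both trajectories have height $O(\tau)$. Since $\bar v_2$ and $\partial_x\bar v_2$ are $O(y)$, the vertical component of (13) then gives
$$|\operatorname{Im}(Z_t-\bar Z_t)|\le C\tau^2T.$$

Let $\varphi$ be smooth near $0$ and vanish on $y=0$. Put $Q=\bar v\cdot\nabla\varphi$ and $c_\varphi=\partial_x\partial_y\varphi(0)$. Then $Q$ vanishes on $y=0$, and
$$Q=c_\varphi y+O\big(y(|z|+t)\big).$$
The trajectory estimates imply $Q(t,Z_t)-Q(t,\bar Z_t)=O(\tau^2T)$. The vanishing moments of $w_k$ imply
$$\int Q(t,\bar Z_t)\,dm=O(\tau^4|m|),\qquad \int\varphi\,dm=O(\tau^4|m|).$$
So only the bump term in (13) matters:
$$
\frac d{dt}\int\varphi(Z_t)\,dm=-8\tau c_\varphi\int y\operatorname{Re}h'\Big(\frac{z+t}\tau\Big)dm+O(\tau T^2|m|).
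$$

Integrate in time. The term $h(z/\tau)$ at $t=0$ is negligible, because $|z/\tau|\ge D^2/2$. With $\beta_k=\tau^5b_k$, the definitions of $\kappa$ and $r_k$ give
$$
\int\varphi(Z_t)\,dm=\beta_k\big(-8c_\varphi U_k(s)+O(\tau^{4/5})\big). \tag{14}
$$
The error is uniform for $\varphi$ bounded in $C^5$. The reflected statement holds for the upper half of $m^2$.

**Step 3: the reaction of the base.** Apply (14) to $\varphi=\nabla_zG(z,\cdot)$, with $z$ near the base. It shows that tape $k$ generates only velocity $O(\beta_k)$ there. Hence $|Z-\bar Z|\le CT\beta_2$ on the base, and (12) gives
$$
\int K_k\,dm_t^0=O(T\beta_2)\qquad(k=2,3). \tag{15}
$$

For $k=1$ we need a better bound, which comes from symmetry. The weight $\hat J$ is even under reflection, while $m^0$ and $m^2$ are odd. Thus $Z^\sharp_t(z)=Z_t(z^*)^*$ solves a system of the form (11) with the same $m^0$ and $m^2$, and with $m^1$ replaced by minus its reflection.

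Let $d_0$ and $d_2$ be the suprema of $|Z-Z^\sharp|$ on the supports of $m^0$ and $m^2$. The base is at a fixed distance from the tapes, and $\beta_1\ge\tau^{17}$. Therefore
$$
\dot d_0\le C\lambda(d_0)+C|m^2|d_2+C\beta_1,\qquad \dot d_2\le C\lambda(d_0+d_2)+Cb_1 .
$$
By (7), $d_0+d_2\le CTb_1$. Since $|m^2|\le\tau^5$, the first inequality then gives $d_0\le CT\beta_1$. The function $K_1$ is even under reflection, so
$$
2\int K_1\,d(m^0_t+m^2_t)=\int\big(K_1(Z_t)-K_1(Z^\sharp_t)\big)\,d(m^0+m^2)=O(T\beta_1). \tag{16}
$$

**Step 4: conclusion.** Put $A_k=\int K_k\,d(m_t^0+m_t^1+m_t^2)$. Since $c_{K_k}=k^2$, equations (14)–(16) give
$$
A_k=\beta_k\big(-8k^3U_k+O(\tau^{4/5})\big)\quad(k=1,2),\qquad A_3=O(\beta_2).
$$
For all $k$, $|A_k|\le Ce^{2k}$. By (4) and Lemma 4(d), the driver contributes
$$
-(1+O(\tau^{44}))\,\frac{\tau\Gamma}{\pi}\sum_{k\ge1}\frac{\tau^{7k}}kA_kV_k
$$
to (10). By the choice of $b_k$, the first two terms are $U_kV_k+O(\tau^{4/5})$. The remaining terms sum to $O(\tau^4)$. ∎

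## 6. The tracers

Work near $x_n'$, in the time variable $s=t/\mu$ and the chart $p$.

The field generated by tracer $n$ has size and log-Lipschitz constant at most $\tau^{E/5-O(1)}\le\tau^{20}$ near $\mathcal K$. Mollify it at scale $e^{-1/\tau}$ and add it to the left side of (10). Call the result $V$. Then $V$ still satisfies (10), and the true velocity is $V+O(e^{-1/\tau})$.

The error in (10) has time integral $o(1)$, by (2). The functions $r_k$ are Schwartz and $D\to\infty$. So Lemma 3 gives the following, for $n<M$.

**(F1)** On $[0,s_0]$ and on $[s_N,t_{n-1}/\mu]$, we have $\int\|V\|_{C^1(\mathcal K)}ds=o(1)$.

**(F2)** On each $[s_j,s_{j+1}]$, this integral is at most $C$. Trajectories starting in $R$ stay at a fixed distance from $\partial\mathcal K$. The flow map $P_j$ of $V$ over this interval satisfies $\|P_j-P\|_{C^1(R)}\le2\varepsilon$.

For $n=M$, (F1) holds on all of $[0,t_{M-1}/\mu]$.

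Choose $\chi\in C_c^\infty(\operatorname{int}R)$ with $0\le\chi\le1$, equal to $1$ on both rectangles $\{|p_1\mp\frac12|\le\frac14,\ |p_2|\le\frac54\}$. The function
$$
\eta_n(z)=\prod_{j=0}^{N}\chi\big(Z_{\mu s_j}(z)-x_n'\big) \tag{17}
$$
selects particles that remain in the horseshoe.

**Lemma 7.** *For every admissible datum and $n<M$, the function $\eta_n$ is supported in $x_n'+R$, and*
$$
\int\eta_n\,dz\ge\tau^{2E/3},\qquad \|\eta_n\|_{C^{1/2}}\le\tau^{-C}.
$$

*Proof.* The support statement follows from (F1).

Let $R^0_\pm=\{|p_1\mp\frac12|\le\frac15,\ |p_2|\le1\}$. Consider a curve in $\{|p_2|\le1\}$ joining $p_1=-1$ to $p_1=1$. It has a subarc crossing each $R_\pm^0$. By (F2), the image of either subarc after one step contains another such curve.

Thus, on each horizontal line $|p_2|\le1$ at time $s_0$, all $2^{N+1}$ itineraries through $R^0_\pm$ are realized. By (F2), points within $\frac1{40}(8+3\varepsilon)^{-N}$ of a realizing point follow the same itinerary inside $\{\chi=1\}$. Different itineraries give disjoint intervals. Fubini's theorem, invariance of $J\,dz$ and (2) now give
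$$\int\eta_n\ge c\,2^N(8+3\varepsilon)^{-N}\ge\tau^{2E/3}.$$

A trajectory with $\eta_n>0$ stays at a fixed distance from $\partial\mathcal K$ until time $s_N$. Its distance $r$ to a nearby trajectory satisfies $\dot r\le\Lambda(s)r+\tau^{20}\lambda(r)$, with $\int\Lambda\le CN$. Hence $r\le\tau^{-C}r(0)^{1/2}$, as long as this quantity is small. This proves the Hölder bound. ∎

**Choice of the tracers.** Define the target signals
$$
\sigma_1=\tau_1^{10E/11},\qquad \sigma_{n+1}=\frac{\tau_n^E\,J_n'\,e^{-x_n'}}{\mu_nD_n^2}.
$$
They satisfy
$$
\sigma_n=\tau_n^{10E/11+O(1)}. \tag{18}
$$

Fix $M\ge2$. The *seed* $\phi_M$ is the positive multiple of $\chi(\cdot-x_M')$ with $\int H_1\phi_MJ\,dz=\sigma_M$. By (18), it is a tracer at stage $M$.

Given tracers at stages $1,\dots,M-1$, let $Z$ be the flow for which tracer $M$ is zero. Let $\tilde Z$ be the flow for which tracer $M$ is $\phi_M$. Define $\eta_n$ by (17), using $Z$, and put
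$$
I_n=\int\eta_n\big(H_1(Z_{t_n})-H_1(\tilde Z_{t_n})\big)J\,dz,\qquad a_n=\frac{\sigma_n}{\max(I_n,\ \sigma_n\tau_n^{-E/5})}.
$$

Replacing the given tracers by $(-a_n\eta_n)_{n<M}$ defines a map from the closed convex set of such families to itself. It is continuous in the uniform norm by Section 4, and compact by Lemma 7. Schauder's theorem gives a fixed point.

From now on we use this fixed point. Thus **tracer $n$ is $-a_n\eta_n$ in both solutions for $n<M$, and the two initial data differ only by the seed.**

## 7. The cascade

For a cluster $\iota$, let $\nu_t^\iota$ be its vorticity measure in the seeded solution minus its measure in the unseeded one. Write $\nu_t^n$ for tracer $n$. Define
$$
\|\nu\|=\sup\Big\{\int\varphi\,d\nu:\ |\varphi|,|\nabla\varphi|\le e^{-x}\Big\},\qquad \Sigma_n(t)=\int H_1\,d\nu^n_t .
$$
Then $|\Sigma_n|\le\|\nu^n\|$. By (5), if $z$ is at horizontal distance at least $2$ from the support of $\nu$,
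$$
|\nabla G\nu(z)|\le Ce^x\|\nu\|. \tag{19}
$$

The next lemma shows that the drivers, and the tracers whose horseshoes have not started, give negligible feedback.

**Lemma 8.** *Let $n\le M$ and $t\le t_n$. Call all drivers and all tracers $l<n$ passive. Then*
$$
\sum_{\iota\ \mathrm{passive}}\|\nu^\iota_t\|\le Ct_n\sup_{t'\le t}\sum_{l\ge n}\|\nu^l_{t'}\|+Ce^{-1/t_n}.
$$

*Proof.* In both solutions, a passive cluster stays within bounded distance of a fixed abscissa $x_\iota$, where $J\asymp J_\iota$. For drivers this is (9). For tracer $l<n$ it follows from (F1), since $t_n\le\mu_l$.

Let $d_\iota$ be the supremum of $|\tilde Z-Z|$ over the cluster, and let $\alpha_\iota$ be the supremum of the absolute value of its vorticity. Then $\sum\alpha_\iota\le1$, and
$$\|\nu^\iota\|\le Ce^{-x_\iota}J_\iota\alpha_\iota d_\iota.$$

Write
$$\frac d{dt}(\tilde Z-Z)=v(\tilde Z)-v(Z)+(\tilde v-v)(\tilde Z).$$
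Estimate the first difference by Lemma 5 for drivers. For tracers use (10) and the log-Lipschitz bound on their own field. In $\tilde v-v$, use (6) for the cluster itself and (19) for the others. This gives
$$
\dot d_\iota\le\Lambda_\iota(t)d_\iota+C\lambda(d_\iota)+Ce^{x_\iota}J_\iota^{-1}\sum_{\iota'}\|\nu^{\iota'}\|,\qquad \int_0^{t_n}\Lambda_\iota\le1 .
$$
By (7),
$$\|\nu_t^\iota\|\le C\alpha_\iota\Big(t_n\sup_{t'\le t}\sum_{\iota'}\|\nu_{t'}^{\iota'}\|+e^{-1/t_n}\Big).$$
Sum over the passive clusters and absorb their contribution on the right. ∎

**Proposition 9.** *There is a constant $C_*$ such that, for $L_1$ large and all $1\le n\le M$:*

*(i) $\|\nu_t^n\|\le C_*\sigma_n$ for $0\le t\le t_{n-1}$;*

*(ii) $\sigma_n/2\le\Sigma_n(t)\le2\sigma_n$ for $t_n\le t\le t_{n-1}$;*

*(iii) the measure of tracer $n$ has total variation at most $C_*e^{x_n'}\tau_n^{-3}\sigma_n$.*

*Moreover, $\Sigma_n(t_n)=\sigma_n$ for $n<M$.*

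*Proof.* We use downward induction on $n$. The seed moves by $o(1)$ up to time $t_{M-1}$, so the statements hold for $n=M$.

Assume them for all larger indices and put $\delta=\tau^E$, where $\tau=\tau_n$. Below, $o(1)$ may depend on $C_*$, but the constants $c,C$ do not.

For a particle with $\eta_n>0$, let $p(s)$ and $\tilde p(s)$ be its two positions in the chart. Put $q=\tilde p-p$. Let $\bar d(s)$ be the supremum of $|q|$ over all such particles and all times up to $s$. We work while $\bar d\le\tau^{1/2}$, so that both trajectories lie in $\mathcal K$. The estimates will give $\bar d\le\tau$, which closes this assumption.

We have
$$\dot q=V(\tilde p)-V(p)+F,$$
where $F$ is $\mu(\tilde v-v)(\tilde Z)$, written in the chart, plus $O(e^{-1/\tau})$.

**Step 1: the forcing for $s\le s_N$.** There are four contributions.

- By (4), the stream function of $\nu^{n+1}$ near $x_n'$ is $-\pi^{-1}\Sigma_{n+1}e^x\sin y$. The remainder has gradient $O(e^{2x-x_{n+1}}\|\nu^{n+1}\|)=o(e^x\sigma_{n+1})$.
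- By (iii) and (18), $\sum_{l\ge n+2}\|\nu^l\|\le\tau^{11E/10-O(1)}=o(\sigma_{n+1})$.
- By (6), tracer $n$ itself contributes at most $C\tau^{E/5}\lambda(\bar d)$. Also $\|\nu^n\|\le C\tau^{E/5}\bar d$.
- By Lemma 8, the passive clusters have total norm at most $o(\sigma_{n+1})+\tau^{E/5}\bar d$.

Now use (19), the bound $\lambda(r)\le C(r+e^{-1/\tau})/\tau$, and the definition of $\sigma_{n+1}$. We obtain
$$
F=\frac{\delta}{D^2}\Big(\frac{\Sigma_{n+1}}{\sigma_{n+1}}V_0(\tilde p)+o(1)\Big)+O(\tau^{10}\bar d). \tag{20}
$$
The ratio $\Sigma_{n+1}/\sigma_{n+1}$ is bounded by $C_*$. For $s\ge1$ it lies in $[1/2,2]$, because $t_{n+1}\le\mu$.

**Step 2: waiting.** On $[0,s_0]=[0,D^2]$, (F1) and (20) first give $\bar d(s_0)\le C\delta$. They then give
$$
q(s_0)=\frac\delta{D^2}\int_1^{D^2}\frac{\Sigma_{n+1}}{\sigma_{n+1}}V_0(\tilde p)\,ds+o(\delta).
$$
Write $q^j=q(s_j)$. By Lemma 3(a), every particle satisfies the case $j=0$ of
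$$
|q^j_2|\le q^j_1,\qquad c\delta(8-3\varepsilon)^j\le q^j_1\le C\delta(8+3\varepsilon)^j. \tag{21}
$$

**Step 3: amplification.** Suppose (21) holds up to some $j<N$. For $l\le j$ and $s\in[s_l,s_{l+1}]$, (F2) and (20) give
$$
|q(s)|\le Cq_1^l+C\int_{s_l}^s|F|,\qquad \int_{s_l}^{s}|F|\le \frac{C\delta}D+\tau^9\bar d(s).
$$
Taking suprema and absorbing the last term yields $\bar d(s_{j+1})\le C\delta(8+3\varepsilon)^j$. By (2) and (21), this is at most $C\tau^{-1}q_1^j$ for *each* particle. Consequently
$$\int_{s_j}^{s_{j+1}}|F|=o(q_1^j).$$

The point $p(s_j)$ lies in $\operatorname{supp}\chi$. So $p(s_j)$ and $\tilde p(s_j)$ lie in the same rectangle $R_\pm$, and (F2) gives
$$
\big|q^{j+1}-(8q_1^j,\ q_2^j/8)\big|\le3\varepsilon q_1^j .
$$
This proves (21) for $j+1$, with the same constants.

Since $\delta8^N\in[\tau^2/8,\tau^2]$, we conclude that
$$
\tau^3\le q_1^N\le C\tau^{3/2},\qquad |q(s)|\le Cq_1^N\quad(s\le s_N). \tag{22}
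$$

**Step 4: the output.** By Lemma 3(a) and (21), every particle satisfies
$$
H_1(Z_{t_n})-H_1(\tilde Z_{t_n})\asymp e^{-x_n'}q_1^N>0. \tag{23}
$$
Thus there is no cancellation in $I_n$. By Lemma 7,
$$
I_n\ge c\,e^{-x_n'}\tau^3\int\eta_nJ\,dz\ge\tau^{2E/3+O(1)}\ge\sigma_n\tau^{-E/5}.
$$
The last inequality holds for large $E$, by (18) and because $\frac{10}{11}-\frac15>\frac23$.

Hence $a_n=\sigma_n/I_n$, which says that $\Sigma_n(t_n)=\sigma_n$. The first inequality for $I_n$ also gives (iii). By (22) and (23), for $t\le t_n$,
$$
\|\nu_t^n\|\le Ce^{-x_n'}a_n\int\eta_nq_1^NJ\,dz\le Ca_nI_n=C\sigma_n .
$$

**Step 5: holding the output.** Let $n\ge2$ and $t_n\le t\le t_{n-1}$. Apply Lemma 8 with index $n-1$, and bound the tracers $l\ge n-1$ by their amplitudes. This gives
$$\sum_\iota\|\nu^\iota_t\|\le C\tau_{n-1}^{E/5}.$$
Therefore $|F|\le\tau^{10}$ on this interval. By (F1), (2) and (22),
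$$p(s)=p(s_N)+o(1),\qquad q(s)=q^N+o(q_1^N).$$
So the difference in (23) changes by a factor $1+o(1)$, uniformly over the particles. This proves (ii) and the rest of (i).

The constants obtained in (i) and (iii) do not depend on $C_*$. Choose $C_*$ larger than them, and then take $L_1$ large. ∎

## 8. Proofs of the main results

### Proof of Theorem 1

Fix $L_1$ large enough for all the preceding statements, and let $M\to\infty$.

**The data.** Driver $n$ and tracer $n$ have supremum at most $C\tau_n^{1/2}$. By Lemma 7 and Koebe's distortion theorem, their $C^{1/2}(\overline\Omega)$ norms are at most $\tau_n^{-C}$. By interpolation, their $C^\alpha$ norms are summable in $n$, uniformly in $M$, for some $\alpha>0$.

The seeds tend to zero uniformly. Along a subsequence, both families of data therefore converge uniformly to the same $\omega_0\in C^\alpha(\overline\Omega)$. We may also assume that each $a_n$ converges.

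**The solutions.** For $x_n\le x\le x_{n+1}$, Lemma 4 and (5) give $|\nabla\psi|\le CJ_n\|\omega\|_\infty$ and $J\ge c\tau_n^{150}J_n$. Since $J_n\le C\tau_n^{1000}$, the physical velocity satisfies
$$
|u|=J^{-1/2}|\nabla\psi|\le C\tau_n^{425}\|\omega\|_\infty .
$$
Thus $u$ is continuous at the tip, and $\|u\|_\infty\le C\|\omega\|_\infty$.

Fix $T$ and a compact subset of $\overline\Omega\setminus\{0\}$. By Lemma 5, trajectories that meet this set during $[0,T]$ stay in a larger compact subset, independent of $M$. There the velocities are uniformly log-Lipschitz.

Along a further subsequence, the flows and their inverses converge locally uniformly. The vorticities are uniformly small near the tip, again by Lemma 5. So the vorticities and velocities converge uniformly on $[0,T]\times\overline\Omega$, for every $T$.

The limits $\omega$ and $\tilde\omega$ solve (1) with datum $\omega_0$. They are transported by their area-preserving flows and conserve energy.

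**Regularity.** Away from the tip, local Schauder estimates show that the flow has one more derivative than the datum. By (17), each tracer is a smooth function of finitely many time slices of the flow $Z$. The drivers are smooth. Starting from $\omega_0\in C^\alpha$, induction gives $\omega_0\in C^\infty(\overline\Omega\setminus\{0\})$.

The same estimates propagate this spatial regularity for each limit solution. The regularity in time follows from
$$\partial_t\omega=-u\cdot\nabla\omega,\qquad \partial_t\psi=-\Delta^{-1}\operatorname{div}(u\omega).$$

**Nonuniqueness.** Let $\zeta_n(x)$ be a continuous cutoff equal to $1$ on $[x_n+4,x_{n+1}-4]$ and supported in $(x_n+2,x_{n+1}-2)$. By (9) and Proposition 9, passing to the limit gives
$$
\int_S\zeta_nH_1\,(\tilde\omega-\omega)(t_n)\,J\,dz=\sigma_n>0\qquad\text{for every }n. \tag{24}
$$
Thus the two solutions differ at every time $t_n$.

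Finally, replace the seed by $\xi\phi_M$, with $\xi\in[0,1]$, keeping all other data fixed. At level $M$, the integral in (24) with $n=1$ depends continuously on $\xi$. It equals $0$ at $\xi=0$ and $\sigma_1$ at $\xi=1$. For any prescribed value in $[0,\sigma_1]$, choose $\xi_M$ attaining it and pass to the limit as above. This gives a continuum of distinct solutions with datum $\omega_0$. ∎

### Proof of Corollary 2

Suppose $b=1$ for $x>x_*$. Keep only the stages $n\ge n_0$, with $n_0$ large, and work on $[0,t_{n_0}]$.

Let $\zeta(x)$ be a smooth cutoff that vanishes for $x<x_*+1$ and equals $1$ for $x>x_*+2$. If $m$ is supported in $x>x_*+3$, write the lake stream function as $\zeta Gm+\psi'$. Then $\psi'$ solves the elliptic problem of the lake with source $-[\Delta,\zeta]Gm$ and the prescribed circulation. This problem is uniquely solvable with finite energy [HLM].

For $x>x_*+2$, the function $\psi'$ is harmonic and vanishes on the sides of the strip. So for $x>x_*+3$ the stream function has the form
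$$
Gm+\psi_0+\int\mathcal R(\cdot,z')\,dm(z'),
$$
where $\psi_0$ is independent of $m$. Here $\psi_0=O(e^{-x})$ and $\mathcal R=O(e^{-x-x'})$, with all derivatives.

The kernel $G+\mathcal R$ still satisfies (5), (6) and (19) in this region. The two extra terms are smooth, so Section 4 applies unchanged. At stage $n$ they are $O(e^{-x_n})=O(\tau_n^{500}J_n)$, and they are absorbed in Step 0 of Proposition 6. In (20), $\psi_0$ cancels, and $\mathcal R$ changes the leading term by a relative amount $O(e^{-2x_n})$.

All the estimates therefore hold, and we obtain two limits satisfying (24) for $n\ge n_0$. Their vorticity stays in the region where $b=1$, so both solve the lake equations. ∎
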